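\documentclass{amsart}
\usepackage{fullpage,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\hO}{\widehat{\mathcal{O}}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bk}{\boldsymbol{\kappa}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\ho}{\mathbin{\widehat{\otimes}}}
\DeclareMathOperator{\Hom}{Hom}
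\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ev}{ev}
\newcommand{\Fr}{\mathrm{Fr}}

\begin{document}
\title{The Bloch--Kato conjecture in rank zero for triple products of weight two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Bloch--Kato Selmer group of the triple product of three newforms of weight two vanishes if the central $L$-value does not. The result holds at every good prime $p\geq 7$ where the Galois image is large and one of the three $p$-th Fourier coefficients is non-zero. For three elliptic curves without complex multiplication, no two of them geometrically isogenous, these primes have density one.

The weights are balanced, so the central value is given by a period on a definite quaternion algebra, which carries no diagonal cycle. We pass to the Shimura curve ramified at $p$. The three forms do not occur in its classical cohomology, but they do occur with coefficients in the ring of functions on a $p$-adic disc. Cup products then give global Galois cohomology classes, and an explicit reciprocity law expresses their dual exponentials in terms of the definite period. The Selmer group is bounded by differentiating these classes at Taylor--Wiles primes.
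\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $f_1,f_2,f_3$ be newforms of weight two and trivial character, and let $N$ be the product of their levels. Fix a prime $p$ and an embedding of their Fourier coefficients in a finite extension $F$ of $\Q_p$. Let $V_i$ be the $F$-linear representation of $G_\Q$ attached to $f_i$, normalized so that a geometric Frobenius at $\ell\nmid Np$ has characteristic polynomial $X^2-a_\ell(f_i)X+\ell$. The representation
\[
V:=V_1\otimes V_2\otimes V_3(2)=\Hom(V_2\otimes V_3,V_1)
\]
is isomorphic to $V^*(1)$, and the conjecture of Bloch and Kato \cite{BK} predicts that
\begin{equation}\label{F BK}
L(f_1\times f_2\times f_3,2)\neq 0\quad\Longrightarrow\quad H^1_f(\Q,V)=0.
\end{equation}
Since the weights $(2,2,2)$ are balanced, the archimedean sign is $-1$. A non-zero central value therefore requires the product of the finite signs to be $-1$. By \cite{Pr,HK,GK,Ich}, the value is then governed by a finite sum
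\[
I(\phi_1,\phi_2,\phi_3)=\sum\nolimits_y\phi_1(y)\phi_2(y)\phi_3(y)
\]
over a class set of a definite quaternion algebra $B$. This is the period interpolated by Greenberg and Seveso \cite{GS}, and later by Hsieh \cite{Hs}. One motivation for \cite{GS} is the expectation that it controls the Selmer group.

Two methods are available for problems of this kind. The first applies when the product of the finite signs is $+1$. One then deforms the diagonal cycles from balanced to unbalanced weights, where they compute central values (see \cite{DR,BSV}). In the definite setting the sign $-1$ occurs in the unbalanced regions, where triple products of curves provide no such cycles. A substitute using Yoshida lifts has been announced by Andreatta, Bertolini, Seveso and Venerucci (see \cite{Da}).

The second method, due to Bertolini and Darmon \cite{BD}, raises the level at an auxiliary prime. It was applied by Liu \cite{Liu} to the tensor induction of an elliptic curve over a totally real cubic field, and in \cite{LTXZZ} to Rankin--Selberg motives of unitary type. For three forms over $\Q$ it was studied by Wang, who states \eqref{F BK} as \cite[Conjecture 1]{Wa}. He finds that the singular quotient at the auxiliary prime has rank three, so that the single class at hand does not bound the Selmer group, and he obtains a result for the symmetric cube. As far as we know, \eqref{F BK} has remained open for three independent forms without complex multiplication.

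We prove \eqref{F BK} under the following hypotheses.
\begin{itemize}
\item[(H1)] $p\geq 7$ and $p\nmid N$.
\item[(H2)] For suitable bases of stable lattices $\VV_i\subset V_i$, the image of $G_\Q$ in $\mathrm{GL}_2(\cO_F)^3$ contains $\mathrm{SL}_2(\Z_p)^3$.
\item[(H3)] $a_p(f_i)\neq 0$ for at least one $i$.
\end{itemize}
No ordinarity is assumed, and the levels are arbitrary.

The proof uses the Shimura curve $X$ of the quaternion algebra obtained from $B$ by interchanging the invariants at $\infty$ and at $p$ itself. The $f_i$ are unramified at $p$, so they do not transfer to this algebra. However, the units of the division algebra at $p$ act on a closed disc in $\mathbb{P}^1$, and the functions on this disc form a local system of Banach algebras $W$ on $X$. We show that $V_2$ and $V_3$ embed in $H^1(X_{\overline\Q},W)$, and that $V_1$ is a quotient of it. Multiplication in $W$ then produces a class in $H^1(\Q,V)$. We compute its dual exponential by evaluating functions at the Hodge--Tate period and taking residues along the edges of the Bruhat--Tits tree. The answer is $I(\phi_1,\phi_2,\phi_3)$ times a factor at $p$, which is non-zero under (H3) for a suitable ordering of the forms (Theorem \ref{T Rec}). Finally, we let $f_1$ vary among the congruent forms of Taylor--Wiles level and take a derivative in the manner of Kolyvagin \cite{Ko}. Here the diamond operators of \cite{TW} replace the Galois groups of ring class fields.

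Several of the geometric ideas come from earlier work. The appearance of forms on $B$ in the $p$-adic cohomology of the tower over $X$ is due to Scholze \cite{Sch2}. The resulting eigenspaces have been described by Li, Su and Wu \cite{LSW} with the methods of Pan \cite{Pan,Pan2}. Their picture is close to that of \S\ref{SS Standard}--\ref{SS Eigenclasses}, although from this circle of ideas we use only geometric Sen theory, in the form given by Rodr\'{\i}guez Camargo \cite{RC1,RC2}. Evaluation at the Hodge--Tate period is the mechanism behind the overconvergent Eichler--Shimura maps of \cite{AIS,CHJ}.

Our results, Theorem \ref{T Main} and Corollary \ref{C Main}, can be summarized as follows.
\begin{itemize}
\item[$(A)$] If (H1), (H2) and (H3) hold and $L(f_1\times f_2\times f_3,2)\neq0$, then $H^1_f(\Q,V)=0$.
\item[$(B)$] Let $E_1,E_2,E_3$ be elliptic curves over $\Q$ without complex multiplication, pairwise non-isogenous over $\overline\Q$, such that $L(E_1\times E_2\times E_3,2)\neq 0$. Then
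\[
H^1_f\big(\Q,V_pE_1\otimes V_pE_2\otimes V_pE_3(-1)\big)=0
\]
for every sufficiently large $p$ at which the curves are not all supersingular.
\end{itemize}
We expect the method to extend to all balanced weights and (H3) to be removable, but we prove neither here. The converse of \eqref{F BK} is not addressed.

\section{Modular forms and $p$-adic differentials}

From now on (H1) and (H2) are in force. Enlarging $F$, we assume that it contains $\Q_{p^2}$ and $p^{1/60}$. Let $C$ be the completion of $\overline F$, with $\ord(p)=1$, and let $\chi$ be the cyclotomic character. Unadorned tensor products are taken over $F$ or $\cO_F$. Signs written $\pm$ depend only on conventions. We put $a_i:=a_p(f_i)$.

\subsection{The trilinear form}

Let $B$ be a definite quaternion $\Q$-algebra, split at the primes not dividing $N$, and let $\bG$ be the adjoint group of $B^\times$. A \emph{level} is an open compact subgroup $K=\prod_{\ell\neq p}K_\ell\subset\bG(\mathbb{A}_f^p)$, small enough for all the arithmetic groups below to act freely. Let $\Sigma$ be the set of primes that divide $Np$ or at which $K$ is not hyperspecial. For a newform $g$ and a Hecke module $Z$, we write $Z[g]$ for the submodule on which $T_\ell=a_\ell(g)$ for all $\ell\notin\Sigma$.

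Let $\mathcal{T}$ be the tree of $\mathrm{PGL}_2(\Q_p)$, with set of vertices $\mathcal{T}_0$ and set of oriented edges $\mathcal{T}_1$. The origin and the terminus of an edge define maps $o,t:\vec Y_K\to Y_K$ between the finite sets
\[
\vec Y_K:=\bG(\Q)\backslash\big(\mathcal{T}_1\times\bG(\mathbb{A}_f^p)/K\big),\qquad
Y_K:=\bG(\Q)\backslash\big(\mathcal{T}_0\times\bG(\mathbb{A}_f^p)/K\big).
\]
Let $\vec S(K,R)$ and $S(K,R)$ be the modules of $R$-valued functions on these sets. We have $o_*t^*=t_*o^*=T_p$ and $o_*o^*=p+1$. Put
\[
\partial\phi:=(p+1)t^*\phi-o^*T_p\phi,\qquad I_K(\phi_1,\phi_2,\phi_3):=\sum\nolimits_{y\in Y_K}\phi_1(y)\phi_2(y)\phi_3(y).
\]
Let $g$ be a weight two newform of level prime to $p$. By multiplicity one, $S(K,F)[g]$ is zero or absolutely irreducible under the Hecke algebra of $K$. The operator $T_p$ acts on it as $a_p(g)$, and $\vec S(K,F)[g]$ is the direct sum of its images under $o^*$ and $t^*$. Hence
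\begin{equation}\label{F partial}
\partial:S(K,F)[g]\overset{\sim}{\longrightarrow}\vec S(K,F)[g]\cap\ker(o_*).
\end{equation}
If $T_p\phi_i=c_i\phi_i$ for $i=1,2,3$, the projection formula gives
\begin{equation}\label{F edge sum}
\sum\nolimits_{e\in\vec Y_K}(t^*\phi_1\cdot o^*\phi_2\cdot\partial\phi_3)(e)=\big((p+1)c_2-c_1c_3\big)I_K(\phi_1,\phi_2,\phi_3).
\end{equation}

The $L$-value enters only through the following result. It combines Jacquet's conjecture, proved in \cite{HK,HK2}, with the non-vanishing of the local trilinear forms on spherical vectors, proved in \cite{Pr}.

\begin{theorem}\label{T HK}
Suppose that $L(f_1\times f_2\times f_3,2)\neq0$. Then there are $B$ as above, a level $K$ which is hyperspecial at all $\ell\nmid Np$, and $\phi_i\in S(K,\cO_F)[f_i]$ such that $I_K(\phi_1,\phi_2,\phi_3)\neq0$.
\end{theorem}

\subsection{Eigendifferentials}

Let $\mathcal{H}_p$ be the Drinfeld half plane over $F$. The affinoid $\cA_v\subset\mathcal{H}_p$ above a vertex $v$ is the complement in $\mathbb{P}^1$ of $p+1$ open discs, indexed by the edges $e$ with origin $v$. A differential on $\cA_v$ has a residue $\Res_e$ at each of these discs. The residues add up to zero, and they vanish on exact forms. Let $P_e\subset\mathbb{P}^1(\Q_p)$ be the set of rational points of the disc indexed by $e$.

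Write $S(K,\Omega^1)$ for the space of $\bG(\Q)$-equivariant maps $\eta:\mathcal{T}_0\times\bG(\mathbb{A}_f^p)/K\to\Omega^1(\mathcal{H}_p)$. We define $\Res\eta\in\vec S(K,F)$ by $(e,b)\mapsto\Res_e\eta(o(e),b)$.

\begin{proposition}\label{P eta}
Let $f$ be one of the $f_i$ and let $\phi\in S(K,F)[f]$. There is $\eta\in S(K,\Omega^1)[f]$ with $\Res\eta=\partial\phi$.
\end{proposition}

\begin{proof}
Let $\mathcal{D}$ be the space of $\bG(\Q)$-equivariant families $(\mu_{e,b})$, where $\mu_{e,b}$ is a locally analytic distribution on $P_e$. These are the $p$-adic forms of \cite{GS} in classical weight two. Taking total masses gives a surjection $\mathcal{D}\to\vec S(K,F)$ which commutes with the $T_\ell$ and with $U_p$. Differentiation identifies its kernel $\mathcal{D}'$ with a twist of the space of $p$-adic forms of classical weight zero, and multiplies $U_p$ by $p$. In particular all the slopes on $\mathcal{D}'$ are at least $1$.

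The polynomial $U_p^2-a_p(f)U_p+p$ kills $\vec S(K,F)[f]$. Since $U_p$ is compact, the primary parts of $\mathcal{D}'$, $\mathcal{D}$ and $\vec S(K,F)$ for this polynomial are finite dimensional and form a short exact sequence. We claim that the eigenvalues $a_\ell(f)$ do not occur in the primary part of $\mathcal{D}'$.

Suppose that they do. Then the polynomial has a root of slope $1$, so $f$ is ordinary and $V_f|_{G_{\Q_p}}$ contains an unramified line. Moreover, $V_f(1)$ is attached to an ordinary $p$-adic eigenform of weight zero, so it also contains an unramified line (see \cite{Ch,Wi}). Thus $V_f|_{G_{\Q_p}}$ is decomposable. But $f$ has no complex multiplication, by (H2), and Zhao \cite[Theorem 1]{Zh} has proved that the representation of an ordinary weight two newform without complex multiplication is indecomposable at $p$. This proves the claim.

It follows that $\partial\phi$ lifts to some $\mu\in\mathcal{D}[f]$. As $o_*\partial\phi=0$, the distribution $\mu_{v,b}:=\sum_{o(e)=v}\mu_{e,b}$ on $\mathbb{P}^1(\Q_p)$ has total mass zero. On such distributions the Poisson transform
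\[
\eta(v,b):=\Big(\int\frac{d\mu_{v,b}(u)}{x-u}\Big)dx
\]
is $\mathrm{PGL}_2(\Q_p)$-equivariant (cf.\ \cite{Te}). Its residue at $e$ is $\mu_{v,b}(P_e)$, as required.
\end{proof}

\section{The Shimura curve ramified at $p$}

\subsection{Uniformization and the Hodge--Tate period}

Let $B'$ be the indefinite quaternion algebra which is ramified at $p$ and agrees with $B$ at the other finite places. Let $X=X_K$ be the Shimura curve over $\Q$ for the adjoint group of $B'^\times$, of level $K\cdot K_p$, where $K_p:=\cO_{B'_p}^\times/\Z_p^\times$. Shrinking the level at $p$ gives a pro-\'etale $K_p$-torsor $\widetilde X\to X$, which extends to a smooth proper model of $X$ over $\Z[1/\Sigma]$. The theorem of \v{C}erednik and Drinfeld \cite[III, \S5]{BC} states that
\[
X_F^{\mathrm{an}}=\bG(\Q)\backslash\big(\mathcal{H}_p\times\Z/2\Z\times\bG(\mathbb{A}_f^p)/K\big),
\]
compatibly with the action of $\bG(\mathbb{A}_f^p)$. Here $\mathrm{PGL}_2(\Q_p)$ acts on $\Z/2\Z$ through $\ord\circ\det$. The theorem also states that $\widetilde X$ comes from a $\mathrm{PGL}_2(\Q_p)$-equivariant torsor on $\mathcal{H}_p\times\Z/2\Z$.

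A $C$-point of $X$ determines a special formal $\cO_{B'_p}$-module $\mathcal{G}$ over $\cO_C$. Write $\cO_{B'_p}=\Z_{p^2}[\Pi]$ with $\Pi^2=p$. Under $\Z_{p^2}$ the module $\omega_{\mathcal{G}^\vee}$ splits as a sum of two lines $\omega_0\oplus\omega_1$. Let $\delta\in[0,1]$ be the valuation of $\Pi:\omega_1\to\omega_0$, so that $1-\delta$ is the corresponding valuation on $\mathrm{Lie}\,\mathcal{G}$. By Drinfeld's description of the moduli space \cite[I, II]{BC}, the function $\delta$ factors through the reduction map to $\mathcal{T}\times\Z/2\Z$. It is affine on every edge, with values $0$ and $1$ at the two ends. The vertices with $\delta=1$ form one orbit, which maps bijectively to $\mathcal{T}_0$. Therefore
\[
\cA:=\{\delta=1\}=\bigsqcup\nolimits_{y\in Y_K}\cA_y
\]
is a union of copies of $\cA_v$, and there is a residue map $\Res:\Omega^1(\cA)\to\vec S(K,F)\cap\ker(o_*)$. For rational $0<d\leq1$, every connected component of $\{\delta\geq d\}$ contains exactly one $\cA_y$. An element of $S(K,\Omega^1)$ defines a differential on $\{\delta>0\}$.

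A point of $\widetilde X$ also determines a generator of $T_p\mathcal{G}$ over $\cO_{B_p'}$, up to $\Z_p^\times$. Let $(h_0,h_1)\in\omega_0\oplus\omega_1$ be its image under the Hodge--Tate map. The Hodge--Tate period map is
\[
z:\widetilde X_F\longrightarrow\mathbb{P}^1_F,\qquad z=\Pi h_1/h_0.
\]
It is invariant under $\bG(\mathbb{A}_f^p)$. An element $k=d+c\Pi$ of $\cO_{B_p'}^\times$ multiplies $h_0$ by $cz+d$, and sends $z$ to
\[
kz=\frac{\bar dz+p\bar c}{cz+d}.
\]
In what follows $r$ and $r'$ denote elements of $\frac1{60}\Z$ in the open interval $(1/6,5/6)$. The conditions $\ord z\geq r$ and $\ord z\leq r$ are $K_p$-invariant. They define quasi-compact open subsets $\cU_r$ and $\cU'_r$ which cover $X_F$.

\begin{lemma}\label{L Estimate}
We have $\{\delta\geq r+1/6\}\subset\cU_r\subset\{\delta\geq r-1/6\}$. The sets $\cU_r$, $\cU'_r$ and $\cU_r\cap\cU'_r$ are affinoid.
\end{lemma}

\begin{proof}
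The cokernel of the Hodge--Tate map $T_p\mathcal{G}\otimes_{\Z_p}\cO_C\to\omega_{\mathcal{G}^\vee}$ is killed by $p^{1/(p-1)}$ \cite[Th\'eor\`eme II.1.1]{Fa}, hence by $p^{1/6}$. Its image is generated by $h_0,\Pi h_1\in\omega_0$ and $h_1,\Pi h_0\in\omega_1$. So $\ord h_0\leq1/6$ if $\delta>1/6$, and $\ord h_1\leq1/6$ if $\delta<5/6$. The inclusions follow from
\[
\ord z=\delta+\ord h_1-\ord h_0.
\]
We also see that $\cU_r$ misses $\{\delta=0\}$ and that $\cU'_r$ misses $\cA$. A quasi-compact open subset of a smooth proper curve which contains no component of the curve is affinoid \cite{FM}.
\end{proof}

\subsection{Functions on a disc}

Let $W_r:=F\langle w/p^r\rangle$ be the algebra of functions on the disc $\ord w\geq r$, and let $W_r^+$ be its unit ball. The group $K_p$ acts on the disc by the formula above. This makes $W_r$ a locally analytic representation, and the action on $W_r^+/p^n$ factors through a finite quotient. We regard $W_r$ as a local system on $X$. For $r<r'$ there are restriction maps $W_r\to W_{r'}$.

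By (H2) we can fix a prime $\ell_0\nmid Np$ with $\ell_0\equiv1$ and $a_{\ell_0}(f_i)\equiv0$ modulo the maximal ideal of $\cO_F$, for all $i$. All our levels will be hyperspecial at $\ell_0$. The operator
\[
\sh:=T_{\ell_0}^2-(\ell_0+1)^2
\]
has unit eigenvalues on the $f_i$. It kills $H^0$ and $H^2$ of $X_{\overline\Q}$ with coefficients in $W_r^+/p^n$, because the Hecke action on the geometric components of the tower is through a group of exponent two. The group $H^1(X_{\overline\Q},W^+_r/p^n)$ is a union of finite Hecke modules, so the idempotent $\be:=\lim\sh^{j!}$ acts on it. Set
\[
\bH_r=\bH_r(K):=\varprojlim\nolimits_n\be H^1(X_{\overline\Q},W_r^+/p^n).
\]
This module is torsion free, and $\bH_r/p^n$ is the $n$-th term of the limit. That term embeds in the cohomology of a finite cover which trivializes $W_r^+/p^n$. Hence the Eichler--Shimura relation $\Fr_\ell^2-T_\ell\Fr_\ell+\ell=0$ holds on $\bH_r$ for $\ell\notin\Sigma$.

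Let $k$ be $\Q$, $F$ or $C$, and let $Z$ be a Banach representation of $G_k$ with a stable lattice. Since $\sh$ kills the other two rows of the Hochschild--Serre spectral sequence, $H^i(G_k,\bH_r\ho Z)$ is a canonical direct summand of $H^{i+1}(X_k,W_r\ho Z)$. We again write
\[
\be:H^{i+1}(X_k,W_r\ho Z)\longrightarrow H^i(G_k,\bH_r\ho Z)
\]
for the projection. It is defined integrally, is functorial in $Z$, and commutes with pull-backs and traces between levels. On its kernel $\sh-u$ is bijective for every $p$-adic unit $u$. So eigenvectors of $\sh$ with unit eigenvalue lie in the summand, and eigenfunctionals with unit eigenvalue factor through $\be$.

\subsection{Sen theory}

Let $\hO$ be the completed structure sheaf on the pro-\'etale site, and put $\cF_r:=W_r\ho\hO$. Apply the primitive comparison theorem \cite[Theorem 5.1]{Sch} to the finite subsystems of $W_r^+/p^n$ and pass to the limit. This gives
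\begin{equation}\label{F Prim}
H^i(X_k,W_r\ho C(j))=H^i(X_k,\cF_r(j))\qquad(k=F,C).
\end{equation}
We recall from \cite[Corollary 6.19 and Remark 6.20]{Sch} that, for a smooth affinoid curve $Z$ over $F$, the non-zero cohomology groups of $\hO$ and $\hO(1)$ are
\begin{equation}\label{F Tate}
\begin{aligned}
H^0(Z,\hO)&=\cO(Z),& H^1(Z,\hO)&=\cO(Z)\log\chi,\\
H^1(Z,\hO(1))&=\Omega^1(Z),& H^2(Z,\hO(1))&=\Omega^1(Z)\log\chi.
\end{aligned}
\end{equation}
In particular, a class in $H^1(Z,\hO)$ is determined by its restrictions to open subgroups of the inertia groups of the classical points. Over $C$ we have $H^1(Z_C,\hO)=\Omega^1(Z)\ho C(-1)$.

Let $\cN$ be the invertible $\hO$-module obtained by descending $z^*\Omega^1_{\mathbb{P}^1}$ to $X$. Over $\cU_r$ we can take first order jets at $z$:
\[
(\ev,\ev'):\cF_r\longrightarrow\hO\oplus\cN,\qquad\Phi\longmapsto\big(\Phi(z),\Phi'(z)\,dw\big).
\]
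The map $\ev$ is a ring homomorphism. Let $\nu$ be the projection from the pro-\'etale site of $X_C$ to its \'etale site. The next result is \cite[Theorems 3.3.2 and 3.3.4]{RC1} together with \cite[Theorem 1.1.4]{RC2}. For modular curves it is due to Pan \cite{Pan}.

\begin{theorem}\label{T Sen}
There is a Galois equivariant isomorphism $\cN^{-1}\simeq\Omega^1_X\otimes_{\cO_X}\hO(-1)$. Let $\mathcal{M}$ be an $\hO$-vector bundle, or the sheaf $Z\ho\hO$ attached to a locally analytic Banach representation $Z$ of $K_p$. There is a functorial operator $\theta:\mathcal{M}\to\mathcal{M}\otimes_{\hO}\cN^{-1}$, with natural identifications
\[
\nu_*\mathcal{M}=\nu_*\ker\theta,\qquad R^1\nu_*\mathcal{M}=\nu_*\operatorname{coker}\theta.
\]
It vanishes on $\hO$ and on $\cN$. On $Z\ho\hO$ it is the action of the nilpotent radical of the Borel subalgebra which fixes $z$.
\end{theorem}

\begin{lemma}\label{L Shrink}
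There is an exact sequence
\[
0\to H^1(X_C,\cO_X)\to H^1(X_C,\cF_r)\to H^0(X_C,R^1\nu_*\cF_r)\to0.
\]
For $r<r'$, the map $R^1\nu_*\cF_r\to R^1\nu_*\cF_{r'}$ vanishes over $\cU'_r$, and over $\cU_r$ it kills the kernel of $(\ev,\ev')$.
\end{lemma}

\begin{proof}
Up to a unit, $\theta$ is $(w-z)^2\partial_w$ over $\cU_r$ and $(1-w/z)^2\partial_w$ over $\cU'_r$. Its kernel is $\hO$, so the sequence comes from the Leray spectral sequence. For the second assertion, note that a function on a closed disc has a primitive on every smaller disc. Over $\cU_r$, a function with vanishing first order jet is divisible by $(w-z)^2$. Over $\cU'_r$, the function $1-w/z$ is invertible on the disc $\ord w\geq(r+r')/2$. In both cases the functions in question lie in the image of $\theta$ after restriction to $\ord w\geq r'$.
\end{proof}

For all $r$ and $r'$, the cocycle
\[
\gamma_k:=\log\frac{kz-kw}{z-w}=\log\frac{\mathrm{nrd}(k)}{(cz+d)(cw+d)}\qquad(k=d+c\Pi)
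\]
defines a class $\gamma\in H^1(\cU_r,\cF_{r'})$ over $F$. These classes are compatible with restrictions and with pull-backs between levels.

\begin{lemma}\label{L gamma}
The class $\gamma$ has the following properties.
\begin{itemize}
\item[$(1)$] $\ev'(\gamma)$ generates the line bundle $R^1\nu_*\cN$ over $\cU_r$.
\item[$(2)$] $\ev(\gamma)=\pm\log\chi$ in $H^1(\cU_r,\hO)$.
\item[$(3)$] If $r<r'$, then $\gamma$ vanishes in $H^1(\cU_r\cap\cU'_r,\cF_{r'})$.
\end{itemize}
\end{lemma}

\begin{proof}
The tautological sequence on $\mathbb{P}^1$ gives, after a twist, an extension $0\to\cN\to\mathcal{M}\to\hO\to0$. Over $\cU_r$, splitting it by the point $\infty$ represents its class by the cocycle $\pm c\,dw/(cz+d)$, that is, by $\pm\ev'(\gamma)$. By Theorem \ref{T Sen}, the image of $\theta$ on $\mathcal{M}$ is $\cN\otimes\cN^{-1}$. Hence $R^1\nu_*\cN\to R^1\nu_*\mathcal{M}$ is zero and the connecting map is onto. This is $(1)$.

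We check $(2)$ at a classical point. There an element $\sigma$ of inertia acts on the generator of $T_p\mathcal{G}$ through some $k$. We have $cz+d=\sigma h_0/h_0$, so $\log(cz+d)$ is a coboundary. Moreover $\mathrm{nrd}(k)^2=\det(\sigma\,|\,T_p\mathcal{G})=\chi(\sigma)^2$.

Over $\cU_r\cap\cU'_r$, the cocycle $\gamma_k$ is the sum of the coboundary of $\log(1-w/z)\in\cF_{r'}$ and the $\hO$-valued cocycle $\log(kz/z)$. At a classical point the latter is the coboundary of $\log z\in C$. This proves $(3)$.
\end{proof}

\section{The explicit reciprocity law}

In this section $\cU:=\cU_{1/4}$, $\cU':=\cU'_{1/4}$, $W:=W_{2/3}$, $\cF:=\cF_{2/3}$ and $\bH:=\bH_{2/3}$. We shall use twice that the eigenvalues of $f_i$ do not occur in the finite dimensional space $H^1(X_C,\cO_X)$. This follows from the Jacquet--Langlands correspondence, because $p\nmid N$.

\subsection{Standard classes}\label{SS Standard}

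\begin{definition}
A class in $H^1(X_F,\cF)$ is \emph{standard} if it restricts to $0$ on $\cU'$ and to $\varphi\gamma$ on $\cU$, for some $\varphi\in\cO(\cU)$.
\end{definition}

Standard classes are preserved by pull-backs and traces between levels.

\begin{lemma}\label{L Square}
The cup product of two standard classes is zero.
\end{lemma}

\begin{proof}
Let $Z\subset\cU$ be the complement of $\cU'$. The two classes lift to elements $x_2,x_3$ of $H^1_Z(X_F,\cF)=H^1_Z(\cU,\cF)$. By Lemma \ref{L gamma} $(3)$, $\gamma$ lifts to an element $\widetilde\gamma$ of the same group. A cup product of two classes with support in $Z$ does not change if one factor is replaced by a class with the same image in $H^1(\cU,\cF)$. Thus
\[
x_2\cup x_3=x_2\cup\varphi_3\widetilde\gamma=\varphi_2\varphi_3\,\widetilde\gamma\cup\widetilde\gamma,
\]
which vanishes by graded commutativity.
\end{proof}

\begin{proposition}\label{P Standard}
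Let $f$ be one of the $f_i$, and let $x\in H^1(X_F,\cF_{1/4})[f]$. The image of $x$ in $H^1(X_F,\cF)$ is standard, for a function $\varphi$ with the following property: if $\varphi$ vanishes on $\cA$, then the image of $x$ in $H^1(X_C,\cF)$ is zero.
\end{proposition}

\begin{proof}
By Lemma \ref{L gamma} $(1)$, the jet of $x$ over $C$ lies in
\[
H^1(\cU_C,\hO\oplus\cN)=\big(\Omega^1(\cU)\ho C(-1)\big)\oplus\big(\cO(\cU)\ho C\big)\ev'(\gamma).
\]
It is $G_F$-invariant, so it equals the jet of $\varphi\gamma$ for a unique $\varphi\in\cO(\cU)$. This $\varphi$ is again an eigenvector. By Lemma \ref{L gamma} $(3)$ and the Mayer--Vietoris sequence, there is $x'\in H^1(X_F,\cF_{1/3})$ which is $\varphi\gamma$ on $\cU$ and $0$ on $\cU'$.

Apply Lemma \ref{L Shrink} with $r=1/3$ and $r'=2/3$. It shows that the image of $x-x'$ in $H^1(X_C,\cF)$ lies in $H^1(X_C,\cO_X)^{G_F}$. As $H^0(X_C,\cF)=H^0(X_C,\cO_X)$, inflation and restriction give
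\[
x=x'+\xi+b\log\chi\quad\text{in }H^1(X_F,\cF),
\]
with $\xi\in H^1(X_F,\cO_X)$ and $b\in H^0(X_F,\cO_X)$. The class $\xi$ vanishes on the affinoids $\cU$ and $\cU'$. Now restrict to these and apply $\sh$, which kills $b$ and multiplies $x$ and $\varphi$ by the same unit. We find that $x$ is standard.

If $\varphi$ vanishes on $\cA$, then it vanishes on $\{\delta\geq5/12\}$ by analytic continuation. By Lemma \ref{L Estimate}, this set is contained in $\cU$ and contains $\cU_{7/12}$. Lemma \ref{L Shrink}, now with $r=7/12$, places the image of $x$ in $H^1(X_C,\cO_X)[f]=0$.
\end{proof}

\subsection{Evaluation in de Rham cohomology}

Put $\mathrm{B}_2:=\mathrm{B}_{\mathrm{dR}}^+/\Fil^2$, and let $\mathbb{B}_2$ be the corresponding period sheaf. It is an extension of $\hO$ by the square zero ideal $\hO(1)$, and the connecting maps between the groups \eqref{F Tate} are $\pm d$. Writing $H^1_{\mathrm{dR}}(\cA):=\Omega^1(\cA)/d\cO(\cA)$, we get
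\[
H^1(\cA,\mathbb{B}_2)=H^1_{\mathrm{dR}}(\cA)\oplus S(K,F)\log\chi,\qquad H^2(\cA,\mathbb{B}_2)=H^1_{\mathrm{dR}}(\cA)\log\chi.
\]
The cup product is given by
\begin{equation}\label{F Product}
(\omega+\psi\log\chi)\cup(\omega'+\psi'\log\chi)=(\psi'\omega-\psi\omega')\log\chi.
\end{equation}

By a \emph{lift} over $\cA_v$ we mean a $K_p$-equivariant section $\widetilde z$ of $\mathbb{B}_2$ on the tower over $\cA_v$ which reduces to $z$. Locally, lifts form a torsor under $\cN^{-1}(1)\simeq\Omega^1\otimes\hO$. The class of this torsor lies in $\Omega^1(\cA_v)\log\chi$. It vanishes at every classical point. Indeed, the dual of $T_p\mathcal{G}$ is de Rham, and a de Rham period outside $\Fil^1$ lifts the Hodge--Tate line equivariantly. So lifts exist.

Two lifts differ by a section $\xi$ of $\cN^{-1}(1)$. We call them \emph{equivalent} if the differential
\[
\xi\cdot\ev'(\gamma)\in H^1(\cA_v,\hO(1))=\Omega^1(\cA_v)
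\]
has no residues. The equivalence classes form an affine space under a subspace of $F^{p+1}$, on which the stabilizer $\mathrm{PGL}_2(\Z_p)$ of $v$ acts. The first congruence subgroup acts by translations. As its abelianization is finite, it acts trivially, and averaging gives a fixed class. We fix such a class and transport it by $\mathrm{PGL}_2(\Q_p)$ to all the vertices with $\delta=1$. At every level we choose a lift $\widetilde z$ over $\cA$ in these classes. Evaluation at $\widetilde z$ is a ring homomorphism
\[
\ev_{\widetilde z}:W\ho\mathrm{B}_2\longrightarrow\mathbb{B}_2
\]
over $\cA$, which induces $\ev$ on both graded pieces.

Let $x\in H^1(X_F,W\ho\mathrm{B}_2)$ have standard reduction, with function $\varphi$. We define $\psi(x)\in S(K,F)$ and $R(x)\in\vec S(K,F)\cap\ker(o_*)$ by
\[
\ev_{\widetilde z}(x)=\omega+\psi(x)\log\chi,\qquad R(x):=\Res\omega.
\]

\begin{lemma}\label{L Hecke}
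We have $\psi(x)=\pm\varphi|_\cA$. The maps $\psi$ and $R$ commute with the pull-backs and traces induced by $\bG(\mathbb{A}_f^p)$, hence with the Hecke algebra of $K$.
\end{lemma}

\begin{proof}
The first assertion is Lemma \ref{L gamma} $(2)$. In particular $\varphi$ is constant on every $\cA_y$. Changing $\widetilde z$ by $\xi$ changes $\omega$ by $\varphi\,\xi\cdot\ev'(\gamma)$, so $R(x)$ depends only on the equivalence classes of the lifts. These classes are compatible with the maps between levels, and those maps are split coverings over $\cA$.
\end{proof}

\subsection{The eigenclasses}\label{SS Eigenclasses}

For every $r$, consider the composite
\[
\rho:\bH_r\ho C\subset H^1(X_C,\cF_r)\overset{\ev}{\longrightarrow}\Omega^1(\cA)\ho C(-1)\overset{\Res}{\longrightarrow}\vec S(K,F)\otimes C(-1).
\]
It commutes with $G_F$, with restriction to smaller discs, and with pull-backs and traces. The image of $H^1(\cA_{v,C},\hO^+)$ in $\Omega^1(\cA_v)\ho C(-1)$ is bounded, by the computation in a toric chart in \cite[Lemmas 5.5 and 5.6]{Sch}. Since $\cA$ is a union of copies of $\cA_v$,
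\begin{equation}\label{F Bounded}
\text{$\rho$ is bounded, by a constant which does not depend on the level.}
\end{equation}

For a newform $g$ of weight two put $D_g:=(V_g\otimes\mathrm{B}_{\mathrm{dR}}^+)^{G_F}$. This is the usual de Rham module of $V_g|_{G_{\Q_p}}$, and $\Fil^1D_g=(V_g\otimes C(1))^{G_F}$ is a line in it. We write $D_i:=D_{f_i}$.

\begin{proposition}\label{P Eigenclass}
Let $i\in\{2,3\}$ and $0\neq\phi_i\in S(K,F)[f_i]$. There are a class
\[
\mathbf{x}_i\in H^1(X_\Q,W^+\otimes\VV_i^*)[f_i]
\]
and a basis $\psi_i,R_i$ of $D_i^*$ with the following property. For every $v\in D_i$, the class $\mathbf{x}_i(v)\in H^1(X_F,W\ho\mathrm{B}_2)$ has standard reduction, and
\[
\psi(\mathbf{x}_i(v))=\psi_i(v)\phi_i,\qquad R(\mathbf{x}_i(v))=R_i(v)\,\partial\phi_i.
\]
\end{proposition}

\begin{proof}
By the Eichler--Shimura relation and Chebotarev's theorem, each $\sigma\in G_\Q$ satisfies on $\bH_r[f_i]$ its characteristic polynomial on $V_i$. By \cite{BLR}, a representation with this property is a sum of copies of $V_i$. Thus
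\[
\bH_r[f_i][1/p]=V_i\otimes M_r,\qquad M_r:=\Hom_{G_\Q}(V_i,\bH_r[f_i][1/p]).
\]
Let $M$ be the image of $M_{1/4}$ in $M_{2/3}$. An element $m\in M$ belongs to the summand $H^0(G_\Q,\bH\otimes V_i^*)$ of $H^1(X_\Q,W\otimes V_i^*)$, and so defines classes $m(v)$ for $v\in D_i$. They have standard reduction, by Proposition \ref{P Standard}.

We first find $m$ such that $R(m(v))\neq0$ for $0\neq v\in\Fil^1D_i$. Take $\eta$ as in Proposition \ref{P eta}, and view it as a section of $R^1\nu_*\hO(1)$ over $\cU_{1/5}\subset\{\delta>0\}$. By Lemma \ref{L Shrink}, its image in $R^1\nu_*\cF_{1/4}(1)$ vanishes over $\cU_{1/5}\cap\cU'_{1/5}$. So it extends by zero to a global section, which is an eigenvector. Since $f_i$ does not occur in $H^1(X_C,\cO_X)$, this section lifts to
\[
H^1(X_C,\cF_{1/4}(1))[f_i]=\bH_{1/4}[f_i]\ho C(1).
\]
The map $\rho$ sends the lift to $\Res\eta=\partial\phi_i\neq0$. By continuity, $\rho\circ m\neq0$ for some $m\in M$. The map $\rho\circ m$ is $G_F$-equivariant, so it kills the first summand of $V_i\otimes C=C\oplus C(-1)$. Hence it is non-zero on $\Fil^1D_i$, where it coincides with $v\mapsto R(m(v))$.

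Next fix $v_0\notin\Fil^1D_i$. The map $M\to S(K,F)[f_i]$ given by $m\mapsto\psi(m(v_0))$ is injective. Indeed, if $\psi(m(v_0))=0$, then Lemma \ref{L Hecke} and Proposition \ref{P Standard} show that $m\otimes1$ kills the non-zero image of $v_0$ in $V_i\otimes C$. As $V_i$ is irreducible, $m=0$.

This injection is equivariant for the Hecke algebra of $K$. Its source is non-zero and its target is absolutely irreducible, so it is an isomorphism. By \eqref{F partial} and Schur's lemma, there are linear forms $\psi_i,R_i$ on $D_i$ such that
\[
\psi(m(v))=\psi_i(v)\,\psi(m(v_0)),\qquad R(m(v))=R_i(v)\,\partial\psi(m(v_0))
\]
for all $m$ and $v$. The form $\psi_i$ is non-zero and kills $\Fil^1D_i$, while $R_i$ does not kill $\Fil^1D_i$. So they form a basis. We take the element $m$ corresponding to $\phi_i$, and multiply $m$, $\psi_i$ and $R_i$ by a power of $p$ which makes $m$ integral.
\end{proof}

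\subsection{The dual exponential of the cup product}

Fix $\phi_i$ and $\mathbf{x}_i$ as above, for $i=2,3$. Define
\begin{equation}\label{F Euler}
\cE(a):=\big((p+1)a_2-a\,a_3\big)\,\psi_2\otimes R_3-\big((p+1)a_3-a\,a_2\big)\,R_2\otimes\psi_3,
\end{equation}
a polynomial in $a$ with coefficients in $(D_2\otimes D_3)^*$.

Let $K'$ be a level, and let $u_2,u_3:X_{K'}\to X_K$ be maps induced by elements of $\bG(\mathbb{A}_f^p)$. The same letters denote the corresponding maps $Y_{K'}\to Y_K$. We obtain a class
\[
\mathbf{c}:=\be(u_2^*\mathbf{x}_2\cup u_3^*\mathbf{x}_3)\in H^1\big(\Q,\bH(K')\otimes\VV_2^*\otimes\VV_3^*\big).
\]
It comes from the smooth model, so it is unramified outside $\ell_0$ and the set $\Sigma$ of $K'$.

Let $F'/F$ be finite, and let $\phi\in S(K',F')[g]$, where $g$ is a newform of level prime to $p$ on which $\sh$ acts by a unit. Put
\[
\lambda_\phi:\bH(K')\longrightarrow F'\otimes C(-1),\qquad\lambda_\phi(h):=\sum\nolimits_{e\in\vec Y_{K'}}\phi(t(e))\,\rho(h)(e).
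\]
Fix a generator $\pi_g$ of the line $\Hom_{F'[G_F]}(V_g,F'\otimes C(-1))$. It identifies $\Fil^1D_g$ with $F'$.

\begin{lemma}\label{L Quotient}
There is a unique continuous $G_\Q$-equivariant $\cO_F$-linear map $\Lambda_\phi:\bH(K')\to V_g$ such that $\lambda_\phi=\pi_g\circ\Lambda_\phi$.
\end{lemma}

\begin{proof}
Divide $\bH(K')\otimes F'$ by the intersection of the kernels of the maps $\lambda_\phi\circ\sigma$, for $\sigma\in G_\Q$. On the quotient $T_\ell$ acts as $a_\ell(g)$. As in the previous proof, the quotient has the form $V_g\otimes_{F'}M'$. The map $\lambda_\phi$ embeds $M'$ in $F'\pi_g$, and the lemma follows.
\end{proof}

Set
\[
\kappa_\phi:=\Lambda_{\phi*}\mathbf{c}\in H^1\big(\Q,\Hom(V_2\otimes V_3,V_g)\big).
\]
Recall from \cite[II, Theorem 1.4.1]{Ka} that a local class $\kappa$ becomes $\exp^*(\kappa)\log\chi$ after tensoring with $\mathrm{B}_{\mathrm{dR}}$, and that $\exp^*$ is adjoint to the Bloch--Kato exponential.

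\begin{theorem}\label{T Rec}
The map $\exp^*(\kappa_\phi):D_2\otimes D_3\to D_g$ takes values in $\Fil^1D_g$, and
\[
\pi_g\circ\exp^*(\kappa_\phi)=\pm\,I_{K'}(\phi,u_2^*\phi_2,u_3^*\phi_3)\cdot\cE(a_p(g)).
\]
\end{theorem}

\begin{proof}
Let $v_i\in D_i$ and $x_i:=u_i^*\mathbf{x}_i(v_i)$. By Lemma \ref{L Square} and \eqref{F Prim}, the product $x_2\cup x_3$ vanishes modulo $\Fil^1\mathrm{B}_2$. It is therefore the image of a class $y\in H^2(X_{K',F},W\ho C(1))$. The class
\[
\Lambda_{\phi*}(\be y)\in H^1(G_F,V_g\otimes C(1))=\Fil^1D_g\cdot\log\chi
\]
maps to $\kappa_\phi(v_2\otimes v_3)=\exp^*(\kappa_\phi)(v_2\otimes v_3)\log\chi$ in $H^1(G_F,V_g\otimes\mathrm{B}_2)=D_g\cdot\log\chi$. This proves the first assertion. It also gives the first equality in
\[
\pi_g\big(\exp^*(\kappa_\phi)(v_2\otimes v_3)\big)\log\chi=\lambda_{\phi*}(\be y)=\pm\sum\nolimits_e\phi(t(e))\Res_e\ev(y).
\]
For the second equality, note that the last expression is an eigenfunctional in $y$ with unit eigenvalue for $\sh$. So it factors through $\be$, and on the image of $\be$ the equality is the functoriality of the Hochschild--Serre spectral sequence.

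The image of $\ev(y)\in\Omega^1(\cA)\log\chi$ in $H^2(\cA,\mathbb{B}_2)$ is $\ev_{\widetilde z}(x_2)\cup\ev_{\widetilde z}(x_3)$, because $\ev_{\widetilde z}$ is a ring homomorphism. By \eqref{F Product},
\[
\Res\ev(y)=\pm\big(o^*\psi(x_2)\cdot R(x_3)-R(x_2)\cdot o^*\psi(x_3)\big)\log\chi.
\]
Lemma \ref{L Hecke} and Proposition \ref{P Eigenclass} give $\psi(x_i)=\psi_i(v_i)u_i^*\phi_i$ and $R(x_i)=R_i(v_i)\partial u_i^*\phi_i$. The theorem now follows from \eqref{F edge sum}.
\end{proof}

\section{Proof of the vanishing of the Selmer group}

Assume now (H3) and $L(f_1\times f_2\times f_3,2)\neq0$. Order the forms so that $a_2$ has the largest complex absolute value among the $a_i$. Then $|a_1a_3|\leq2\sqrt p\,|a_2|<(p+1)|a_2|$, and therefore
\begin{equation}\label{F Nonzero}
\cE(a_1)\neq0.
\end{equation}
Take $B$, $K$ and the $\phi_i$ as in Theorem \ref{T HK}. Put $\VV:=\VV_1\otimes\VV_2^*\otimes\VV_3^*$. This lattice carries a perfect alternating pairing with values in $\cO_F(1)$, by which we identify $\VV$ with $\VV^*(1)$.

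\subsection{Taylor--Wiles primes and the norm relation}

Let $S$ be the localization of $S(K,\cO_F)$ at the maximal ideal of $f_1$. Let $\TT$ be the algebra generated on $S$ by the $T_\ell$ with $\ell\nmid N$, including $T_p$. It is reduced. Since $f_1$ is residually absolutely irreducible, there is a Galois representation $\bV$, free of rank two over $\TT$, which specializes to $\VV_1$ under $f_1:\TT\to\cO_F$. We regard an eigenform $\phi$ as the functional $\phi'\mapsto\sum_y\phi(y)\phi'(y)$.

Let $q\nmid Np\ell_0$ be a prime with $q\equiv1\bmod p^n$, such that $X^2-a_q(f_1)X+q$ has distinct roots in the residue field of $F$. Let $\boldsymbol\alpha,\boldsymbol\beta\in\TT$ be the roots of $X^2-T_qX+q$, and let $\Delta$ be the quotient of $\mathbb{F}_q^\times$ of order $p^n$. We have levels
\[
K(q)\subset K_1(q)\subset K_0(q)\subset K.
\]
Here $K(q)$ is the principal congruence subgroup at $q$, $K_0(q)$ is the Iwahori subgroup, and $K_1(q)$ is the kernel of the ratio of the diagonal entries $K_0(q)\to\Delta$. Let $\pi_0$ and $\pi_1$ be the two degeneracy maps from level $K_0(q)$ to level $K$, with $\pi_0$ the natural one. We use the same letters for their composites with the projection from level $K_1(q)$.

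Let $S_q$ be the localization of $S(K_1(q),\cO_F)$ at the eigenvalues of $f_1$ and at $U_q\equiv\boldsymbol\alpha$. Let $\TT_q$ be the reduced algebra generated on it by the $T_\ell$ with $\ell\nmid Nq$, and let $\bV_q$ be the associated representation. We use the following standard facts (see \cite{TW} and \cite[\S2]{Ta}).
\begin{itemize}
\item[(TW1)] $S_q$ is free over $\cO_F[\Delta]$.
\item[(TW2)] $\bV_q|_{G_{\Q_q}}$ is a sum of two characters, which lift the two residual eigenvalues of Frobenius. A generator $\sigma$ of tame inertia acts on them by $1+\varepsilon$ and $(1+\varepsilon)^{-1}$, where $1+\varepsilon$ is a generator of $\Delta$.
\item[(TW3)] The map $\varsigma:=\pi_{1*}-\boldsymbol\alpha\pi_{0*}$ from $S(K_1(q),\cO_F)$ to $S$ factors through an isomorphism $S_q/\varepsilon\simeq S$. It induces a surjection $\TT_q\to\TT$ which carries $\bV_q$ to $\bV$.
\end{itemize}
To see that the usual isomorphism has the form given in (TW3), observe that the two $U_q$-eigenspaces at level $K_0(q)$ are the images of $\boldsymbol\beta\pi_1^*-\pi_0^*$ and $\boldsymbol\alpha\pi_1^*-\pi_0^*$. The composite of $\pi_{1*}-\boldsymbol\alpha\pi_{0*}$ with the first map is zero, and its composite with the second is the unit $(\boldsymbol\beta-\boldsymbol\alpha)(\boldsymbol\alpha^2-1)$.

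We now interpolate the maps $\Lambda_\phi$ integrally. Fix a basis $e_1,e_2$ of $\bV$ and a continuous $F$-linear form $\mathrm{pr}:C(-1)\to F$ with $\mathrm{pr}(\pi_{f_1}(e_1))\neq0$. By \eqref{F Bounded} we can scale $\mathrm{pr}$ so that $\mathrm{pr}\circ t_*\circ\rho$ is integral at all levels. Let $\lambda:\bH(K_1(q))\to S_q$ be this map followed by the localization. Lift the basis to $\bV_q$. By Nakayama's lemma, $\TT_q[G_\Q]$ surjects onto $\mathrm{End}_{\TT_q}(\bV_q)$. So for $j=1,2$ there is an element $\sum_\tau t_{j,\tau}\tau$ which sends $e_j$ to $e_1$ and kills the other basis vector. Define
\[
\Lambda_q:\bH(K_1(q))\longrightarrow\bV_q\otimes_{\TT_q}S_q,\qquad\Lambda_q(h):=\sum\nolimits_{j,\tau}e_j\otimes t_{j,\tau}\lambda(\tau h).
\]
If $\phi$ is an eigenfunctional on $S_q$ belonging to the newform $g$, then Lemma \ref{L Quotient} gives
\begin{equation}\label{F Specialization}
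(1\otimes\phi)\circ\Lambda_q=\mathrm{pr}(\pi_g(e_1))\cdot\Lambda_\phi.
\end{equation}
These functionals separate the elements of $S_q$. Hence $\Lambda_q$ is $G_\Q$-equivariant and does not depend on the $t_{j,\tau}$. The same construction at level $K$ gives $\Lambda:\bH(K)\to\bV\otimes_\TT S$, and
\begin{equation}\label{F Compatibility}
\varsigma\circ\Lambda_q=\Lambda\circ\pi_{1*}-\boldsymbol\alpha\,\Lambda\circ\pi_{0*}.
\end{equation}

A point of $X_{K_0(q)}$ is a point of $X_K$ together with one of its $q+1$ neighbours, and $\pi_1$ sends it to that neighbour. The group $\mathrm{PGL}_2(\mathbb{F}_q)$ acts simply transitively on triples of distinct points of $\mathbb{P}^1(\mathbb{F}_q)$. So a point of $X_{K(q)}$ is a point of $X_K$ together with three distinct neighbours, the first of which gives its image in $X_{K_0(q)}$. Let $u_2,u_3:X_{K(q)}\to X_K$ send it to the second and the third neighbour, and let $\mathrm{Tr}$ be the trace from level $K(q)$ to level $K_1(q)$. Put
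\[
\bM:=(\bV\otimes_\TT S)\otimes\VV_2^*\otimes\VV_3^*,\qquad\bM_q:=(\bV_q\otimes_{\TT_q}S_q)\otimes\VV_2^*\otimes\VV_3^*,
\]
and define
\[
\bk:=\Lambda_*\be(\mathbf{x}_2\cup\mathbf{x}_3)\in H^1(\Q,\bM),\qquad
\bk_q:=\Lambda_{q*}\mathrm{Tr}\,\be(u_2^*\mathbf{x}_2\cup u_3^*\mathbf{x}_3)\in H^1(\Q,\bM_q).
\]
These classes are unramified outside $Np\ell_0$ and $Np\ell_0q$ respectively. Let $\kappa:=\phi_1(\bk)\in H^1(\Q,\VV)$. It is a non-zero multiple of $\kappa_{\phi_1}$, so Theorem \ref{T Rec} and \eqref{F Nonzero} show that
\begin{equation}\label{F Noncrystalline}
\exp^*(\kappa)\neq0.
\end{equation}

\begin{proposition}\label{P Norm}
Let $b_i:=a_q(f_i)$. We have $\varsigma(\bk_q)=\mathbf{P}_q\bk$, where $\mathbf{P}_q\in\TT$ satisfies
\[
\mathbf{P}_q\equiv b_2b_3T_q-T_q^2-b_2^2-b_3^2+4\pmod{q-1}.
\]
\end{proposition}

\begin{proof}
The curve $X_{K(q)}$ is the locus of distinct triples in the fibre cube of $\pi_0:X_{K_0(q)}\to X_K$. We push $u_2^*\mathbf{x}_2\cup u_3^*\mathbf{x}_3$ forward to the first neighbour, using inclusion and exclusion. By the projection formula, every locus contributes a Hecke multiple of $\mathbf{x}_2\cup\mathbf{x}_3$. The whole cube contributes $b_2b_3T_q$. The three loci where two neighbours coincide contribute $T_q^2$, $b_2^2$ and $b_3^2$. The locus where all three coincide contributes $q+1$. The total is
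\[
b_2b_3T_q-T_q^2-b_2^2-b_3^2+2(q+1).
\]
Pushing forward to the central point gives instead $(q-1)(b_2b_3-T_q)$. Now use \eqref{F Compatibility}.
\end{proof}

\subsection{The local condition at $p$}

We write $\langle\ ,\ \rangle_\ell$ for the local Tate pairings.

\begin{proposition}\label{P Local}
Let $s\in H^1(\Q_p,\VV)$ have image in $H^1_f(\Q_p,V)$, and suppose that $\langle\kappa,s\rangle_p=0$. There is an integer $c$, independent of $q$ and $n$, such that $p^cs$ is the specialization at $f_1$ of a class
\[
\mathbf{s}\in H^1\big(\Q_p,\bV_q^*\otimes\VV_2\otimes\VV_3(1)\big)\quad\text{with}\quad\langle\bk_q,\mathbf{s}\rangle_p=0\ \text{ in }S_q.
\]
Here $\bV_q^*$ is the $\TT_q$-linear dual of $\bV_q$.
\end{proposition}

\begin{proof}
The crystalline Frobenius of $V$ has no eigenvalue $1$, so $s$ is an exponential. Choose a basis $d,d'$ of $D_1^*$ in the Fontaine--Laffaille module of $\VV_1^*$, with $d'$ in $\Fil^0D_1^*$, the annihilator of $\Fil^1D_1$. Write
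\[
s=\exp(d\otimes v+d'\otimes v'),\qquad v,v'\in D_2\otimes D_3.
\]
By Theorem \ref{T Rec}, the hypothesis on $s$ says that $\cE(a_1)(v)=0$. Choose $v''$ with $\cE(a_1)(v'')=1$, and put
\[
\mathbf{v}:=\cE(T_p)(v'')\,v-\cE(T_p)(v)\,v''\in\TT_q\otimes D_2\otimes D_3.
\]
This element specializes to $v$ and satisfies $\cE(T_p)(\mathbf{v})=0$. Its denominator does not depend on $q$.

The Fontaine--Laffaille module of $\bV_q^*$ surjects onto that of $\VV_1^*$, strictly for the filtrations. Lift $d$ and $d'$ to elements $\mathbf{d}$ and $\mathbf{d}'\in\Fil^0$ of it, and let
\[
\mathbf{s}:=p^c\exp(\mathbf{d}\otimes_{\TT_q}\mathbf{v}+\mathbf{d}'\otimes v').
\]
The Hodge filtration of $\bV_q^*\otimes\VV_2\otimes\VV_3(1)$ has its jumps in $[-2,1]$, and $p\geq7$. By \cite[Lemma 4.5]{BK}, $p^2\exp$ sends the Fontaine--Laffaille module of this lattice to integral classes. So $\mathbf{s}$ is integral for some $c$ independent of $q$. Increasing $c$ to kill the torsion of $H^1(\Q_p,\VV)$, we arrange that $\mathbf{s}$ specializes to $p^cs$.

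Let $\phi$ be an eigenfunctional on $S_q$, belonging to $g$. By \eqref{F Specialization}, $\phi(\bk_q)$ is a multiple of the class of Theorem \ref{T Rec} attached to the pull-back of $\phi$ to level $K(q)$. The first assertion of that theorem shows that $\mathbf{d}'\otimes v'$ does not contribute to $\phi\langle\bk_q,\mathbf{s}\rangle_p$. The second shows that the other term contributes a multiple of the specialization of $\cE(T_p)(\mathbf{v})$ at $g$, which is zero. As this holds for every $\phi$, the pairing vanishes.
\end{proof}

\subsection{The descent}

\begin{theorem}\label{T Main}
Assume \textup{(H1)}, \textup{(H2)} and \textup{(H3)}. If $L(f_1\times f_2\times f_3,2)\neq0$, then $H^1_f(\Q,V)=0$.
\end{theorem}

\begin{proof}
Suppose that $s\in H^1_f(\Q,V)$ is non-zero. For $\ell\neq p$ we have $H^1(\Q_\ell,V)=0$, because the Weil--Deligne representation of $V$ is pure of weight $-1$. After scaling, we may therefore assume that $s$ lies in $H^1(\Q,\VV)$, is unramified outside $Np$, and vanishes at the primes dividing $N\ell_0$. Global reciprocity gives $\langle\kappa,s\rangle_p=0$, so Proposition \ref{P Local} applies to $s$. By \eqref{F Noncrystalline}, $\kappa$ and $s$ are linearly independent.

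Fix cocycles representing $\bk$, $\kappa=\phi_1(\bk)$ and $s$. Since $\TT$ is reduced, we can also fix $\mathbf{u}\in\TT$ which kills the kernel of $f_1:\TT\to\cO_F$ and has $u:=f_1(\mathbf{u})\neq0$.

\emph{Step 1: the choice of $q$.} Fix $\alpha\in\Z_p^\times$ with $\alpha^4\not\equiv1\bmod p$. For $m\geq1$, hypothesis (H2) provides $g_m\in G_\Q$ which acts on $\VV_1,\VV_2,\VV_3$ by the diagonal matrices of determinant one with first entries
\[
\alpha^2(1+p^m),\qquad\alpha,\qquad\alpha.
\]
There is a decomposition $\VV=\VV^+\oplus\VV^-\oplus\VV'$, independent of $m$, such that $g_m$ acts on the line $\VV^\pm$ by $(1+p^m)^{\pm1}$ and $g_m-1$ is invertible on $\VV'$. Let $Q(x,y)$ be the pairing of the projections of $x$ and $y$ to $\VV^+\oplus\VV^-$. It is a non-zero quadratic form on $V\oplus V$. Put $Q(g):=Q(\kappa(g),s(g))$.

Let $L$ be the field cut out by $V_1\oplus V_2\oplus V_3$. A central element of $\mathrm{Gal}(L/\Q)$ acts on $V$ as $-1$, so restriction to $G_L$ is injective on $H^1(\Q,V)$. As $V$ is absolutely irreducible, the image of the homomorphism $(\kappa,s):G_L\to V\oplus V$ spans $V\oplus V$. A quadratic form which vanishes on a spanning subgroup is zero. Hence $Q(h)\neq0$ for some $h\in G_L$, which we fix.

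The function $j\mapsto Q(h^jg_m)$ is a quadratic polynomial with leading coefficient $Q(h)$. So $\ord Q(h^jg_m)\leq\ord Q(h)$ for some $j\in\{-1,0,1\}$. Take
\begin{equation}\label{F m}
m>c+\ord u+\ord Q(h),\qquad n:=2m.
\end{equation}
By Chebotarev's theorem there is a prime $q\nmid Np\ell_0$ with a Frobenius $\Fr$ which agrees with $h^jg_m$ modulo $p^n$, both on the $\VV_i$ and under the cocycles $\kappa$ and $s$. Then $q\equiv1\bmod p^n$, the constructions above apply to $q$, and $\ord Q(\Fr)\leq\ord Q(h)$.

By Proposition \ref{P Norm}, the element $P:=f_1(\mathbf{P}_q)$ satisfies
\[
P\equiv-(b_1-2)(b_1-\alpha^2-\alpha^{-2}),\qquad b_1\equiv\alpha^2(1+p^m)+\alpha^{-2}(1+p^m)^{-1}\pmod{p^n}.
\]
Since $\alpha^4\not\equiv1\bmod p$, we get $\ord P=m$.

\emph{Step 2: the derived class.} By (TW1) and (TW3), the module $\bM_q/(p^n,\varepsilon^2)$ is free over $(\cO_F/p^n)[\varepsilon]/(\varepsilon^2)$, and its reduction modulo $\varepsilon$ is $\bM/p^n$. Lift $\mathbf{u}$ to $\TT_q$. We have $\varsigma(\mathbf{u}\bk_q)=P\mathbf{u}\bk$. So the image of $\mathbf{u}\bk_q$ in this module is represented by a cocycle $\widetilde\kappa$ whose reduction modulo $\varepsilon$ is the cocycle $P\mathbf{u}\bk$. Modulo $p^m$ we can then write $\widetilde\kappa=\varepsilon\bk'$, where $\bk'$ is a cocycle with values in $\bM/p^m$. Put
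\[
\kappa':=\phi_1(\bk')\in H^1(\Q,\VV/p^m).
\]
This class is unramified outside $Np\ell_0q$, so $\langle\kappa',s\rangle_\ell=0$ for $\ell\neq p,q$. Proposition \ref{P Local} gives $\varepsilon\langle\bk',\mathbf{s}\rangle_p=0$ in $S_q/(p^m,\varepsilon^2)$. Hence $\langle\bk',\mathbf{s}\rangle_p=0$ in $S/p^m$, and applying $\phi_1$ we get $p^c\langle\kappa',s\rangle_p=0$. By global reciprocity,
\begin{equation}\label{F Reciprocity}
p^c\langle\kappa',s\rangle_q=0\quad\text{in }\cO_F/p^m.
\end{equation}

\emph{Step 3: the pairing at $q$.} As $\bk(\sigma)=0$, we have $\widetilde\kappa(\sigma)=\varepsilon y$ with $y\in\bM/p^n$. The element $\sigma^{p^n}$ acts trivially on $\bM_q/(p^n,\varepsilon^2)$, and $\widetilde\kappa$ vanishes on it. Since $q\equiv1\bmod p^n$, it follows that $\widetilde\kappa(\sigma\Fr)=\widetilde\kappa(\Fr\,\sigma)$, that is,
\[
(\sigma-1)\widetilde\kappa(\Fr)=(\Fr-1)\widetilde\kappa(\sigma).
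\]
By (TW2) we have $\sigma-1=\varepsilon J$, where $J$ acts by opposite signs on the two eigenlines of $\Fr$ in $\bV_q$. Dividing by $\varepsilon$ and applying $\phi_1$, we obtain
\[
Pu\,J\kappa(\Fr)=(\Fr-1)\phi_1(y)\quad\text{in }\VV/p^{2m}.
\]
The operator $J$ has opposite signs on $\VV^+$ and $\VV^-$, and $\Fr-1$ acts on $\VV^\pm/p^{2m}$ as $\pm p^m$. Therefore the projection of $\kappa'(\sigma)$ to $(\VV^+\oplus\VV^-)/p^m$ is a unit multiple of the projection of $u\,\kappa(\Fr)$.

The summand $\VV'/p^m$ has no cohomology at $q$, the action of $G_{\Q_q}$ on $(\VV^+\oplus\VV^-)/p^m$ is trivial, and $s$ is unramified at $q$. So $\langle\kappa',s\rangle_q$ is a unit multiple of $Q(\kappa'(\sigma),s(\Fr))$, hence of $u\,Q(\Fr)$. Now \eqref{F Reciprocity} gives $c+\ord u+\ord Q(\Fr)\geq m$, which contradicts \eqref{F m}.
\end{proof}

\begin{corollary}\label{C Main}
Let $f_1,f_2,f_3$ be newforms of weight two and trivial character, without complex multiplication, none of which is a twist of a Galois conjugate of another. Suppose that $L(f_1\times f_2\times f_3,2)\neq0$. Then $H^1_f(\Q,V)=0$ for every sufficiently large $p$ such that the $a_p(f_i)$ are not all zero, and for every choice of $p$-adic embedding. These primes have density one.
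\end{corollary}

\begin{proof}
For such forms (H2) holds for all large $p$, by \cite[Theorems 3.2.2 and 3.4.2]{Lo}. The primes with $a_p(f_1)=0$ have density zero \cite{Se}.
\end{proof}

Statement $(B)$ of the introduction is the case of rational Fourier coefficients, by modularity and the isogeny theorem. At the primes in question, the Bloch--Kato Selmer group of $V/\VV$ is consequently finite, and so is the Tate--Shafarevich group of $\VV$.

\end{document}
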